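\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Zero--one law and deterministic velocity for random walks in i.i.d.\ random environments, without ellipticity or bounded jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a random walk in an i.i.d.\ random environment on $\Z^d$ is transient in a given direction with probability zero or one. There is no restriction on the dimension, no ellipticity assumption, and no range or moment condition on the jumps. We deduce that the walk has a deterministic limiting velocity whenever its jumps are stochastically dominated by an integrable random variable. In particular, the theorem of Holmes and Salisbury for two-valued environments holds for every nearest-neighbour i.i.d.\ environment.
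\end{abstract}

\section{Introduction}

Let $d\ge1$ and let $\omega=(\omega_x)_{x\in\Z^d}$ be i.i.d.\ random probability measures on $\Z^d$. We write $\EE$ for expectation over $\omega$. Under the quenched law $P^\omega_x$, the walk $(X_t)_{t\ge0}$ is the Markov chain started at $x$ that moves from $y$ to $y+s$ with probability $\omega_y(s)$. The annealed law $P_x$ is the joint law of the environment and the walk. We put $P=P_0$, with expectation $E$.

A step $s$ is \emph{allowed} if $\kappa_s:=\EE\,\omega_0(s)>0$. A \emph{trap} is a finite nonempty set of sites that the chain in $\omega$ cannot leave.

\begin{theorem}\label{thm:01}
For every i.i.d.\ environment on $\Z^d$ and every unit vector $\ell\in\R^d$, one of the following events has $P$-probability one:
\begin{enumerate}
\item[(i)] $X_t\cdot\ell\to+\infty$;
\item[(ii)] $X_t\cdot\ell\to-\infty$;
\item[(iii)] $\limsup X_t\cdot\ell=+\infty$ and $\liminf X_t\cdot\ell=-\infty$;
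\item[(iv)] $X_t\cdot\ell$ is bounded.
\end{enumerate}
Case (iv) holds exactly when all allowed steps are orthogonal to $\ell$ or traps exist with positive probability.
\end{theorem}

\begin{theorem}\label{thm:lln}
Suppose that the i.i.d.\ environment satisfies
\begin{equation}\label{eq:M}
\sum_{r=0}^\infty \operatorname*{ess\,sup}\ \omega_0(\{s:|s|>r\})<\infty .
\end{equation}
Then there is a deterministic $v\in\R^d$ such that $P^\omega_0(X_t/t\to v)=1$ for almost every $\omega$. In particular, this holds for every i.i.d.\ environment with bounded jumps.
\end{theorem}

\subsection*{Previous results}

For nearest-neighbour walks, the case $d=1$ is due to Solomon \cite{So}. Kalikow \cite{Ka} showed under uniform ellipticity that the union of (i) and (ii) has probability zero or one, and asked whether the same holds for (i) alone. Zerner and Merkl \cite{ZM,Z07} answered this for elliptic walks in $d=2$. Sznitman and Zerner \cite{SZ} and Zerner \cite{Z02} showed that $X_t/t$ has a limit taking at most two values. Berger \cite{Be} showed that at most one of these is nonzero for uniformly elliptic walks in $d\ge5$. Holmes and Salisbury \cite{HS14} removed ellipticity from the results of \cite{Ka,SZ,Z02,ZM}.

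The two strongest results in general dimension that I know of date from October 2026. Both concern nearest-neighbour walks.
\begin{itemize}
\item Holmes and Salisbury \cite{HS26} proved, without ellipticity, that the velocity is deterministic if $\omega_0$ takes two values, or more generally takes values in a line segment. They do not prove a zero--one law.
\item OpenAI \cite{OA} announced a solution of the problem for \emph{elliptic} i.i.d.\ environments, as reported in \cite{HS26}.
\end{itemize}

For longer jumps, zero--one laws were proved under nondegeneracy assumptions by Key \cite{Ke} ($d=1$, bounded jumps), Andjel \cite{An} ($d=1$, exponential tails) and Slonim \cite{Sl} ($d=2$, bounded jumps). Rassoul-Agha \cite{Ra} showed that the zero--one law implies the law of large numbers for elliptic finite-range walks.

\subsection*{What is new}

Theorem \ref{thm:lln} removes the restriction on the law of $\omega_0$ in \cite{HS26} and the ellipticity assumption in \cite{OA}. It also removes the nearest-neighbour assumption from both. Theorem \ref{thm:01} needs no hypothesis beyond the i.i.d.\ property, and to my knowledge it is new in this generality even for $d=1$ and $d=2$.

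Section \ref{sec:ex} shows that \eqref{eq:M} cannot be replaced by a uniform bound on the mean jump length. It also shows that both theorems fail for finitely dependent environments, even with bounded jumps.

\subsection*{Method and credit}

Suppose that both (i) and (ii) have positive probability. Take an upward path and an independent downward path, and start the downward path at a high point $z$. If $z$ is independent of the upward path, the two are unlikely to meet far below $z$ (Section \ref{sec:avoid}). An entropy estimate shows that they are still unlikely to meet in the first half of the upward path when $z$ is its endpoint. But in that case they must meet somewhere. Switching paths at the meeting point produces a walk that climbs high and then falls below its starting level. Summed over scales, these essentially disjoint events have infinite total probability, which is absurd (Section \ref{sec:main}).

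The regeneration structure comes from \cite{SZ}, and the use of record times in place of ellipticity from \cite{HS14}. The martingale argument in Lemma \ref{lem:avoid} is that of \cite{ZM,Z07}, and the idea of attaching an opposite path at a regeneration point appears in \cite{Be}. I have not been able to consult the text of \cite{OA}. As I recall it, it plays an entropy bound for contacts of opposite paths against an estimate using the posterior law of an endpoint. Section \ref{sec:main} follows that strategy, and credit for it belongs there. No result of \cite{OA} is used.

The generality comes mainly from three ingredients. Lemma \ref{lem:tail} obtains a polynomial tail bound at each scale, for at least one of the two directions, with no assumption on the jumps. Lemma \ref{lem:pin} replaces ellipticity. Proposition \ref{prop:main} needs a tail bound for only one direction at only one scale.

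\section{Preliminaries}

Fix $\ell$. Call $\ell(x)=x\cdot\ell$ the \emph{height} of $x$, and put
\[
Z_t=\ell(X_t),\qquad A_\pm=\{\pm Z_t\to\infty\},\qquad D_\pm=\{\pm(Z_t-Z_0)\ge0\text{ for all }t\},\qquad p_\pm=P(D_\pm).
\]
Let $T=\inf\{t:Z_t<0\}$, $X[0,t]=(X_0,\dots,X_t)$ and $\mathcal F_t=\sigma(X[0,t])$. A time $t\ge1$ is a \emph{record} if $Z_t>Z_u$ for all $u<t$. It is a \emph{regeneration time} if, in addition, $Z_u\ge Z_t$ for all $u\ge t$.

A finite path $\alpha=(x_0,\dots,x_m)$ has \emph{departure sites} $x_0,\dots,x_{m-1}$ and \emph{weight}
\[
w(\alpha)=\EE\prod_{i<m}\omega_{x_i}(x_{i+1}-x_i).
\]
In a concatenation $\alpha\beta$, the path $\beta$ is translated to start at the end of $\alpha$.

We use independence in the following way. The quenched probability of a finite path depends only on the environment at its departure sites. The quenched probability of a set of infinite paths that avoid a set $F$ depends only on the environment off $F$. Thus $w(\alpha\beta)=w(\alpha)w(\beta)$ if the two pieces have no common departure site. Likewise, given the past at a record time $t$, the environment in $\{x:\ell(x)\ge Z_t\}$ has its original law.

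\begin{lemma}\label{lem:basic}
If all allowed steps have height zero, or traps exist with positive probability, then $Z$ is a.s.\ bounded. Otherwise, $\limsup Z_t$ and $\liminf Z_t$ a.s.\ belong to $\{-\infty,+\infty\}$.
\end{lemma}

\begin{proof}
In the first case $Z\equiv0$. Next suppose that some fixed set $F$ is a trap with probability $\kappa>0$. Translate it so that $0\in F\subset\{x:\ell(x)\ge0\}$. At every record time $t$, the set $X_t+F$ is a trap with conditional probability $\kappa$, so $P(\sup Z<\infty\mid\mathcal F_t)\ge\kappa$. L\'evy's zero--one law gives $\sup Z<\infty$ a.s. Symmetrically, $\inf Z>-\infty$ a.s.

In the remaining case there are a.s.\ no traps. Replacing $\ell$ by $-\ell$ if necessary, fix an allowed step $s$ with $\delta=\ell(s)>0$. At the first visit to any site, the next step is $s$ with conditional probability $\kappa_s$. By the conditional Borel--Cantelli lemma, the following holds a.s.\ for all rational $q$: if infinitely many distinct sites of height above $q$ are visited, then $\limsup Z\ge q+\delta$.

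Hence, on the event that $L=\limsup Z$ is finite, only finitely many sites of height above $L-\delta/2$ are visited. One of them is visited infinitely often. Almost surely its communicating class is closed and is entirely visited. This class is infinite, since there are no traps, and it has a finite nonempty set of highest points.

Almost surely no such class exists. Indeed, let every site in such a class send one unit of mass, divided equally among the highest points of the class. By translation invariance, the expected mass received at $0$ equals the expected mass sent from $0$, which is at most one. But a highest point would receive infinite mass.

So $\limsup Z$ is a.s.\ infinite. If there is an allowed step of negative height, the same argument applies to $\liminf Z$. If not, $Z$ is nondecreasing and the two limits agree.
\end{proof}

A path $(x_0,\dots,x_m)$ with $m\ge1$ is a \emph{bridge} if $\ell(x_0)\le\ell(x_i)<\ell(x_m)$ for all $i<m$.

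\begin{lemma}\label{lem:regen}
Suppose that $P(A_+)>0$.
\begin{enumerate}
\item[(a)] We have $p_+>0$, $D_+\subset A_+$ a.s., and $P(A_+\cup A_-)=1$. On $A_+$ there are a.s.\ infinitely many regeneration times $\tau_1<\tau_2<\cdots$.
\item[(b)] Put $P^+=P(\,\cdot\mid D_+)$ and $\tau_0=0$. Under $P^+$ the \emph{slabs} $(X_t-X_{\tau_{i-1}})_{\tau_{i-1}\le t\le\tau_i}$, $i\ge1$, are i.i.d. For every bridge $\gamma$ from $0$ of length $m$,
\begin{equation}\label{eq:bridge}
P^+(X[0,m]=\gamma,\ m\text{ is a regeneration time})=w(\gamma).
\end{equation}
Under $P(\,\cdot\mid A_+)$, the path $(X_{\tau_1+t}-X_{\tau_1})_{t\ge0}$ has the law of $X$ under $P^+$.
\item[(c)] Under $P^+$, the number of records in $(0,\tau_1]$ has finite mean.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On $A_+$ the height attains its minimum at some time and site. The quenched Markov property and translation invariance give $p_+>0$. By Lemma \ref{lem:basic}, $\inf Z>-\infty$ a.s.\ implies $A_+$. Each record is a regeneration time with conditional probability $p_+$. Apply L\'evy's zero--one law to the event that there is a regeneration time after a given time. It follows that on $\{\sup Z=\infty\}$ there are a.s.\ infinitely many, and so $A_+$ occurs. On $\{\sup Z<\infty\}$, Lemma \ref{lem:basic} gives $A_-$.

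(b) Let $\gamma$ be a path from $0$ that ends at a record. With $P$-probability $w(\gamma)p_+$, the walk follows $\gamma$ and never afterwards goes below its endpoint. Given this, the translated future has the law of $X$ under $P^+$. This proves \eqref{eq:bridge}, and summing over the possible values of $X[0,\tau_1]$ proves the last assertion. The possible slabs are the bridges that are not concatenations of two bridges. By \eqref{eq:bridge}, the first $n$ slabs equal given such bridges $\gamma_1,\dots,\gamma_n$ with probability $w(\gamma_1\cdots\gamma_n)=\prod_i w(\gamma_i)$.

(c) By \eqref{eq:bridge}, the $P^+$-probability that the $k$th record is a regeneration time equals the $P$-probability that a $k$th record occurs before $T$. This is at least $p_+$. By the elementary renewal theorem, the mean in question is at most $1/p_+$.
\end{proof}

By Lemmas \ref{lem:basic} and \ref{lem:regen}(a), Theorem \ref{thm:01} will follow once we rule out
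\begin{equation}\label{eq:coex}
P(A_+)>0\quad\text{and}\quad P(A_-)>0 .
\end{equation}
\emph{We assume \eqref{eq:coex} throughout Sections \ref{sec:tail}--\ref{sec:main}.} Let $P^-=P(\,\cdot\mid D_-)$. Under $P^\pm$, let $S_n$ be the position at the $n$th regeneration time in direction $\pm\ell$. Then $(S_n)$ has i.i.d.\ increments, and $\pm\ell(S_1)>0$.

\section{A tail bound for one of the two directions}\label{sec:tail}

Put $\pi_\pm(a)=P^\pm(|S_1|>a)$.

\begin{lemma}\label{lem:tail}
There is $\delta>0$ such that $\pi_+(a)\,\pi_-(a)\le a^{-\delta}$ for all large $a$.
\end{lemma}

\begin{proof}
Let $T^\pm=\inf\{t\ge1:\pm Z_t\le0\}$ and $q=\min_\pm P(T^\pm=\infty)$. Taking one allowed step of the right sign, followed by $D_\pm$, shows that $q>0$. For $\lambda\ge1$ consider the truncated cones
\[
C_a=\{x\in\Z^d:\ |x|\le\lambda\,\ell(x),\ \ \ell(x)\le a\}.
\]
They contain $0$ and satisfy $C_a+C_a\subset C_{2a}$.

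Let $F^\pm$ be the event that $T^\pm<\infty$ and the walk leaves $\pm C_a$ strictly before $T^\pm$. As $\lambda,a\to\infty$, the sets $C_a$ increase to $\{0\}\cup\{x:\ell(x)>0\}$, so the events $F^\pm$ decrease to the empty set. Fix $\lambda$ and $a_0\ge1$ such that
\[
P(F^+)+P(F^-)\le q^2/4\qquad\text{for all }a\ge a_0 .
\]

Fix $a\ge a_0$. Let $\Gamma^\pm$ be the set of finite paths from $0$, stopped on first leaving $\pm C_a$, on which $\pm\ell>0$ at all positive times. Each of $\Gamma^\pm$ has total weight at least $q$. Call a path in $\Gamma^\pm$ \emph{long} if its endpoint is outside $\pm C_{2a}$, and let $b_\pm$ be the total weight of the long paths.

Let $\alpha\in\Gamma^+$ and $\beta\in\Gamma^-$ be long, with endpoints $x$ and $y$. In $\alpha\beta$, the two pieces depart from sites of $C_a$ and of $x-C_a$ respectively. These sets are disjoint because $x\notin C_a+C_a$. The same reasoning applies to $\beta\alpha$, so
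\[
w(\alpha\beta)=w(\beta\alpha)=w(\alpha)w(\beta).
\]
If $\ell(x+y)\le0$, a walk that begins with $\alpha\beta$ belongs to $F^+$. Otherwise, a walk that begins with $\beta\alpha$ belongs to $F^-$. In either order of concatenation, distinct pairs give disjoint events, because both pieces are stopped at exit times. Therefore
\[
b_+b_-\le P(F^+)+P(F^-)\le q^2/4 .
\]

Thus $b_+\le q/2$ or $b_-\le q/2$. Suppose the former. A path in $\Gamma^+$ that is not long ends in $C_{2a}\setminus C_a$, hence at a height in $(a,2a]$. It is therefore a bridge, it lies in the ball of radius $2\lambda a$, and it ends outside the ball of radius $a$. Put $N(a)=\min\{n:|S_n|>a\}$. By \eqref{eq:bridge},
\[
P^+\big(|S_{N(a)}|\le2\lambda a\big)\ge q/2 .
\]
Let $V_\pm(a)=E^\pm N(a)$. The strong Markov property of $(S_n)$ at $N(a)$ gives
\[
V_+((2\lambda+1)a)\ge(1+q/2)\,V_+(a).
\]
If instead $b_-\le q/2$, the same holds for $V_-$. Both functions are nondecreasing and at least one. So the product $V_+V_-$ grows by a factor of at least $1+q/2$ whenever $a\ge a_0$ is multiplied by $2\lambda+1$. Hence it grows at least as a positive power of $a$.

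Finally, an increment longer than $2a$ forces an exit from the ball of radius $a$, so $\pi_\pm(2a)\le1/V_\pm(a)$.
\end{proof}

\section{Independent opposite paths}\label{sec:avoid}

Under $\bP$, let $X$ and $Y$ be independent paths with laws $P^+$ and $P^-$. For $z\in\Z^d$ put
\[
\sigma_z=\inf\{t\ge0:\ X_t\in z+\{Y_0,Y_1,\dots\}\}.
\]
We compare this with two walks in a common environment. Under $\bQ_z$, first sample $\omega$, and then sample $X$ and $Y$ independently with laws $P_0^\omega$ and $P_z^\omega$. Put $\sigma=\inf\{t\ge0:X_t\in\{Y_0,Y_1,\dots\}\}$. The symbols $Z$, $T$, $\tau_n$ and $S_n$ always refer to $X$.

\begin{lemma}\label{lem:transfer}
For every $z$ and every nonnegative function $\Phi$ on finite paths,
\[
\bE\big[\Phi(X[0,\sigma_z]);\ \sigma_z<\infty\big]\le\frac1{p_+p_-}\,E_{\bQ_z}\big[\Phi(X[0,\sigma]);\ \sigma<T,\ Y\in D_-\big].
\]
\end{lemma}

\begin{proof}
Let $\alpha$ be a path from $0$ of length $m$ with nonnegative heights. Let $B_\alpha$ be the set of paths in $D_-$ that visit the endpoint of $\alpha$ and avoid its departure sites. Then
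\[
\bP(X[0,m]=\alpha,\ \sigma_z=m)\le\frac{w(\alpha)}{p_+}\cdot\frac{P_z(B_\alpha)}{p_-}.
\]
The quenched probabilities of $\alpha$ and of $B_\alpha$ depend on disjoint sets of sites. Hence
\[
w(\alpha)P_z(B_\alpha)=\bQ_z(X[0,m]=\alpha,\ \sigma=m,\ Y\in D_-).
\]
Multiply by $\Phi(\alpha)$ and sum over $\alpha$.
\end{proof}

\begin{lemma}\label{lem:pin}
As $L\to\infty$, $\ \eta(L):=\sup_{x:\,\ell(x)\le-L}\bP(Y\text{ visits }x)\to0$.
\end{lemma}

\begin{proof}
Let $U=\inf\{t:Z_t>0\}$ and $r(L)=P(U<\infty,\ \min_{t<U}Z_t\le-L)$. Then $r(L)\to0$. Fix an allowed step $s$ of positive height. For $\ell(x)\le-L$ and $j\ge1$, put $F_j=\{x,x+s,\dots,x+(j-1)s\}$ and
\[
a_j=P_0^\omega(\text{the walk hits }F_j\text{ before }U),\qquad b_j=P^\omega_{x+js}(D_+),\qquad c_j=\prod_{y\in F_j}\omega_y(s).
\]
Neither $a_j$ nor $b_j$ depends on the environment in $F_j$, and $a_j\ge a_1$.

Consider a walk that hits $F_j$ before $U$, then takes steps $s$ until it reaches $x+js$, and then never goes lower. Since $D_+\subset A_+$ a.s., such a walk a.s.\ has $U<\infty$. By the quenched strong Markov property,
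\[
r(L-j\ell(s))\ge\EE[a_jc_jb_j]=\kappa_s^{\,j}\,\EE[a_jb_j]\ge\kappa_s^{\,j}\,\EE[a_1b_j].
\]
Averaging over $1\le j\le J$ gives
\[
p_+\,\EE a_1\le\frac1J\sum_{j=1}^J\kappa_s^{-j}\,r(L-j\ell(s))+\EE\Big|\frac1J\sum_{j=1}^Jb_j-p_+\Big|.
\]
The last term does not depend on $x$. It tends to zero as $J\to\infty$, by the ergodic theorem for translation by $s$. Since $\bP(Y\text{ visits }x)\le\EE a_1/p_-$, the lemma follows on letting $L\to\infty$ and then $J\to\infty$.
\end{proof}

\begin{lemma}\label{lem:avoid}
As $L\to\infty$, $\ \theta(L):=\sup_z\bP\big(\sigma_z<\infty,\ Z_{\sigma_z}\le\ell(z)-L\big)\to0$.
\end{lemma}

\begin{proof}
Fix an integer $t_0\ge1$. By independence and a union bound, the part of the event with $\sigma_z<t_0$ has probability at most $t_0\eta(L)$. By Lemma \ref{lem:transfer}, the rest has probability at most
\[
(p_+p_-)^{-1}\,\bQ_z\big(t_0\le\sigma<T,\ Z_\sigma\le\ell(z)-L,\ Y\in D_-\big).
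\]
Put $g(x)=P_x^\omega(A_-)$, and split this last event according to the value of $g(X_\sigma)$.

If $g(X_\sigma)\ge1/2$, there is a time $t\in[t_0,T)$ with $g(X_t)\ge1/2$. Stopping at the first such time shows that this has probability at most $2P(t_0<T<\infty)$.

If $g(X_\sigma)<1/2$, then $Y$ visits a site at least $L$ below its start at which $g<1/2$. By translation invariance, this part has probability at most
\[
\rho(L)=P\big(D_-\cap\{\exists t:\ Z_t\le-L,\ g(X_t)<1/2\}\big).
\]
L\'evy's zero--one law under $P_0^\omega$ gives $g(X_t)\to1$ a.s.\ on $A_-$. Hence $\rho(L)\to0$.

Thus $\limsup_{L}\theta(L)\le2P(t_0<T<\infty)/(p_+p_-)$. Now let $t_0\to\infty$.
\end{proof}

\section{Proof of the zero--one law}\label{sec:main}

We first choose windows of heights with bounded overlap. For $k\ge0$ take quantiles $h_k$ and $h_k'$ with
\begin{align*}
P^+(\ell(S_{2^k})<h_k)&\le\tfrac1{10}\le P^+(\ell(S_{2^k})\le h_k),\\
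P^+(\ell(S_{2^{k+1}})>h'_k)&\le\tfrac1{10}\le P^+(\ell(S_{2^{k+1}})\ge h'_k).
\end{align*}
If $j\ge k+6$, then $\ell(S_{2^j})$ is a sum of at least $32$ independent copies of the strictly positive variable $\ell(S_{2^{k+1}})$. So $P^+(\ell(S_{2^j})\le h_k')\le(9/10)^{32}<1/10$, and hence $h_j>h_k'$. Every real number therefore lies in at most six of the intervals $[h_k,h_k']$. Put
\[
\eps_k^+=P\Big(T<\infty,\ \max_{t<T}Z_t\in[h_k,h'_k]\Big),
\]
and define $\eps_k^-$ by the same construction for $-\ell$. Then
\begin{equation}\label{eq:summable}
\sum_k(\eps_k^++\eps_k^-)\le12 .
\end{equation}

We will use the increasing concave function $\varphi(x)=x\log(e/x)$ on $[0,1]$, with $\varphi(0)=0$. For $x\in[0,1]$ and a random variable $\xi\in[0,1]$, integrating the tail shows that
\begin{equation}\label{eq:weak}
\Pr(\xi>y)\le x/y\ \text{ for all }y>0\quad\Longrightarrow\quad \mathrm E\,\xi\le\varphi(x).
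\end{equation}

\begin{proposition}\label{prop:main}
For every $M\ge1$ there are $c>0$ and $K_0$ with the following property. If $K\ge K_0$ is an integer and $\pi_+(2^{MK})\le8^{-K}$, then
\[
\sum_{K\le k<2K}\eps_k^+\ge\frac c{\log K}.
\]
\end{proposition}

\begin{proof}
Let $G$ be the event that the first $4^K$ increments of $(S_n)$ have length at most $2^{MK}$. Then $P^+(G^c)\le2^{-K}$. On $G$, the points $S_n$ with $n\le4^K$ lie in
\[
\Lambda=\{x\in\Z^d:|x|\le2^{(M+2)K}\}.
\]
Choose $C=C(M,d)$ such that $1+\log|\Lambda|\le CK$ for all $K\ge1$.

\medskip
\noindent\emph{Step 1: at many scales, a downward path started at $S_{2n}$ misses the first $n$ slabs.}

Under $P^+(\,\cdot\mid G)$ the first $4^K$ slabs are still i.i.d. For $n\le4^K$, let $H(n)\le CK$ be the Shannon entropy of $S_n$ under this law. For $2n\le4^K$, the mutual information of $X[0,\tau_n]$ and $S_{2n}$ under this law is $H(2n)-H(n)\ge0$. These differences telescope along powers of two. So at least $K/2$ of the integers $k\in[K,2K)$ satisfy
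\begin{equation}\label{eq:good}
H(2^{k+1})-H(2^k)\le2C .
\end{equation}
Fix such a $k$, and put $n=2^k$.

Let $\mu$ be the law of the triple $(X[0,\tau_n],S_{2n},Y)$ under $\bP(\,\cdot\mid G)$, and let $\nu$ be the product of its three marginals. Since $Y$ is independent of $X$, the relative entropy of $\mu$ with respect to $\nu$ is the mutual information in \eqref{eq:good}. Passing to the partition $\{B,B^c\}$ gives, for every event $B$,
\begin{equation}\label{eq:entropy}
\mu(B)\log\frac1{\nu(B)}\le2C+\log2 .
\end{equation}

Let $B$ be the set of triples $(\gamma,z,Y)$ such that $\gamma$ meets $z+Y$ and the endpoint of $\gamma$ has height at most $\ell(z)-L$. The endpoint of $X[0,\tau_n]$ is its highest point. Applying Lemma \ref{lem:avoid} for each fixed $z$ therefore gives
\[
\nu(B)\le\theta(L)/P^+(G)\le2\theta(L).
\]
By \eqref{eq:entropy} we can fix $L$, independently of $K$ and $k$, such that $\mu(B)\le1/20$. Write $\sigma_*=\sigma_{S_{2n}}$. Since $S_{2n}-S_n$ has the law of $S_n$, and $n\ge2^K$, for all large $K$ we get
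\begin{equation}\label{eq:miss}
\bP(\sigma_*\le\tau_n)\le2^{-K}+P^+(\ell(S_n)<L)+\tfrac1{20}\le\tfrac1{10}.
\end{equation}
On the other hand $\sigma_*\le\tau_{2n}$ always holds, because $Y_0=0$.

\medskip
\noindent\emph{Step 2: removing the dependence on the future of $X$.}

Define
\[
m_t(z)=P^+(S_{2n}=z\mid\mathcal F_t),\qquad W_t=\sum_{z\in\Lambda}\max_{u\le t}m_u(z).
\]
We regard $m_t(z)$ as a deterministic function of $X[0,t]$, equal to zero on paths of $P^+$-probability zero. In this way $m_t(z)$ and $W_t$ are also defined under $P$ and $\bQ_z$.

Under $P^+$, each $m_t(z)$ is a martingale with values in $[0,1]$. Doob's maximal inequality, \eqref{eq:weak} and Jensen's inequality give
\[
E^+W_\infty\le\sum_{z\in\Lambda}\varphi(m_0(z))\le|\Lambda|\,\varphi(1/|\Lambda|)=1+\log|\Lambda|\le CK .
\]
Call a finite time $t$ \emph{admissible} if
\[
t<T,\qquad \max_{u\le t}Z_u\in[h_k,h'_k],\qquad W_t\le10CK .
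\]
This is a condition on $X[0,t]$ alone. Let $\mathcal A$ be the set of admissible times, and let $\Lambda'=\{z\in\Lambda:\ell(z)\le h_k'\}$.

For large $K$, each of the five events
\[
\{\sigma_*\le\tau_n\},\quad\{S_{2n}\notin\Lambda\},\quad\{\ell(S_n)<h_k\},\quad\{\ell(S_{2n})>h_k'\},\quad\{W_\infty>10CK\}
\]
has $\bP$-probability at most $1/10$. If none of them occurs, then $S_{2n}\in\Lambda'$ and $\tau_n<\sigma_*\le\tau_{2n}$, and so $\sigma_*\in\mathcal A$. Given $Y$, each $\sigma_z$ is a stopping time for $X$. Using this and then Lemma \ref{lem:transfer}, we obtain
\begin{align}
\frac12&\le\sum_{z\in\Lambda'}\bP(S_{2n}=z,\ \sigma_z\in\mathcal A)
=\sum_{z\in\Lambda'}\bE\big[m_{\sigma_z}(z);\ \sigma_z\in\mathcal A\big]\notag\\
&\le\frac1{p_+p_-}\sum_{z\in\Lambda'}E_{\bQ_z}\big[m_\sigma(z);\ \sigma\in\mathcal A,\ Y\in D_-\big].\label{eq:posterior}
\end{align}

\medskip
\noindent\emph{Step 3: a meeting gives $X$ a chance to fall.}

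Let $f(x)$ be the $P_x^\omega$-probability that the walk reaches a negative height without first reaching a height above $h_k'$. With the convention $\sup\emptyset=0$, put
\[
f^*=\sup_{t\in\mathcal A}f(X_t),\qquad m^*(z)=\sup_{t\in\mathcal A}m_t(z).
\]
By the definition of admissibility, $\sum_{z\in\Lambda}m^*(z)\le10CK$.

Let $z\in\Lambda'$. A walk $Y$ from $z$ that belongs to $D_-$ never exceeds height $h_k'$, and its height a.s.\ tends to $-\infty$. Condition on $(\omega,X)$ and apply the strong Markov property of $Y$ at its first visit to $\{X_t:t\in\mathcal A\}$. This gives
\[
\bQ_z(\sigma\in\mathcal A,\ Y\in D_-\mid\omega,X)\le f^* .
\]
The law of $(\omega,X)$ under every $\bQ_z$ is $P$. So \eqref{eq:posterior} yields
\begin{equation}\label{eq:fstar}
\frac{p_+p_-}2\le E\Big[f^*\sum_{z\in\Lambda'}m^*(z)\Big]\le10CK\,Ef^* .
\end{equation}

For $y>0$ and fixed $\omega$, the first admissible time $t$ with $f(X_t)>y$ is a stopping time. From there, with quenched probability greater than $y$, the walk reaches a negative height before exceeding $h_k'$. The event defining $\eps_k^+$ then occurs. Hence $yP(f^*>y)\le\eps_k^+$, and \eqref{eq:weak} gives $Ef^*\le\varphi(\eps_k^+)$.

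With $c_1=p_+p_-/(20C)$, inequality \eqref{eq:fstar} now gives $\varphi(\eps^+_k)\ge c_1/K$. Since $\varphi\big(c_1/(2K\log K)\big)\sim c_1/(2K)$, for large $K$ this implies
\[
\eps_k^+\ge\frac{c_1}{2K\log K}.
\]
At least $K/2$ values of $k$ satisfy \eqref{eq:good}, and summing over them proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:01}]
Assume \eqref{eq:coex}. Take $\delta$ from Lemma \ref{lem:tail} and $M\ge\max(1,6/\delta)$. For every large $K$, at least one of $\pi_+(2^{MK})$ and $\pi_-(2^{MK})$ is at most $8^{-K}$. Proposition \ref{prop:main}, applied to $\ell$ and to $-\ell$, gives $c>0$ such that
\[
\sum_{K\le k<2K}(\eps_k^++\eps_k^-)\ge\frac c{\log K}\qquad\text{for all large }K .
\]
Summing over $K=2^j$ contradicts \eqref{eq:summable}, because $\sum_j1/j=\infty$. So \eqref{eq:coex} is impossible.

By Lemma \ref{lem:regen}(a), if one of $A_\pm$ has positive probability, then it has probability one. If both have probability zero, Lemma \ref{lem:basic} gives (iii) or (iv). The criterion for (iv) also follows from Lemma \ref{lem:basic}.
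\end{proof}

\section{The law of large numbers}

Assume \eqref{eq:M}. Put $\Delta_t=X_t-X_{t-1}$ and $L_n=\sum_{t\le n}|\Delta_t|$. Let $\zeta$ be a nonnegative integer-valued variable for which $\Pr(\zeta>r)$ is the $r$th term of \eqref{eq:M}. Then $\zeta$ is integrable.

List $\Z^d$ in order of nondecreasing norm, and generate the steps from i.i.d.\ uniform variables by inverse distribution functions. This couples the walk with i.i.d.\ copies $\zeta_t$ of $\zeta$ so that $|\Delta_t|\le\zeta_t$. Hence a.s., for every integer $K\ge0$,
\begin{equation}\label{eq:ui}
\limsup_{n\to\infty}\frac1n\sum_{t\le n}|\Delta_t|\one\{|\Delta_t|>K\}\le\delta_K:=\mathrm E[\zeta;\ \zeta>K].
\end{equation}
Here $\delta_0<\infty$ and $\delta_K\to0$.

The next lemma extends a result of Zerner \cite{Z02} to our setting.

\begin{lemma}\label{lem:zero}
Let $\ell\in\{\pm e_1,\dots,\pm e_d\}$. If $P(A_+)=0$, then $\limsup Z_n/n\le0$ a.s.
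\end{lemma}

\begin{proof}
For an integer $y\ge1$ let $\mathbb H_y=\{x:\ell(x)\ge y\}$, and let $T_y$ be its hitting time. The \emph{offset} of a site $x$ is $\ell(x)-y$. Fix an integer $K\ge1$. Given an integer $M\ge1$, call $y$ \emph{fast} if $T_{y+M}<\infty$ and, up to that time, the walk enters $\mathbb H_y$ at most $K$ times, each time at offset at most $K$. We claim that $M$ can be chosen so that
\begin{equation}\label{eq:fast}
P(y\text{ is fast}\mid\mathcal F_{T_y})\le1/K\qquad\text{for all }y\ge1 .
\end{equation}
We may work on $\{T_y<\infty\}$.

An excursion in $\mathbb H_y$ runs from an entry point up to and including the next step out of $\mathbb H_y$, if there is one. Its \emph{shape} consists of its initial offset and its sequence of steps. Let $\chi_i$ be the shape of the $i$th excursion. Let $\nu_j$ be the annealed law of the shape for a walk started at offset $j$. It depends neither on the starting site nor on $y$. Put $\nu=\nu_0+\dots+\nu_K$.

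For finite shapes $c_1,\dots,c_{i-1}$ and a measurable set $B$ of shapes with initial offset at most $K$, we have
\begin{equation}\label{eq:shapes}
P(\chi_1=c_1,\dots,\chi_{i-1}=c_{i-1},\ \chi_i\in B\mid\mathcal F_{T_y})\le\nu(B).
\end{equation}
To see this, condition also on the environment outside $\mathbb H_y$. The environment inside $\mathbb H_y$ keeps its original law. Start an auxiliary process at $X_{T_y}$, counting this as its first entry. It moves according to $\omega$ outside $\mathbb H_y$. At its $r$th entry, for $r<i$, it performs the steps of $c_r$ deterministically, or is killed if its offset is wrong. Let $q(x)$ be the probability that its $i$th entry is at $x$. Then $\sum_xq(x)\le1$, and $q$ does not depend on the environment in $\mathbb H_y$. The quenched conditional probability of the event in \eqref{eq:shapes} is at most $\sum_xq(x)P_x^\omega(\chi_1\in B)$. Averaging over the environment in $\mathbb H_y$ proves \eqref{eq:shapes}.

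There are countably many finite shapes, and $\nu$ is a finite measure. So we can successively choose finite sets $\mathcal C_1,\dots,\mathcal C_K$ of finite shapes such that, with $N_i=\prod_{r<i}|\mathcal C_r|$,
\[
N_i\,\nu(\text{finite shapes not in }\mathcal C_i)\le1/(2K^2).
\]
Let $B_M$ be the set of shapes with initial offset at most $K$ that reach offset $M$ or more. By Lemma \ref{lem:basic} and $P(A_+)=0$, the event that $Z$ is bounded below and unbounded above is null. Hence $\nu(B_M)\to0$ as $M\to\infty$.

If $y$ is fast, then for some $i\le K$ we have $\chi_r\in\mathcal C_r$ for all $r<i$, while $\chi_i$ has initial offset at most $K$ and either lies in $B_M$ or is finite and outside $\mathcal C_i$. By \eqref{eq:shapes}, the probability in \eqref{eq:fast} is at most $1/(2K)+\nu(B_M)\sum_{i\le K}N_i$. This proves \eqref{eq:fast} for large $M$.

The event that $y$ is fast belongs to $\mathcal F_{T_{y+M}}$. Apply the strong law for bounded martingale differences along each residue class modulo $M$. It gives
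\[
\limsup_{m\to\infty}\frac1m\,\#\{y\le m:\ y\text{ is fast}\}\le\frac1K\qquad\text{a.s.}
\]

A step $\Delta_t$ enters $\mathbb H_y$ for at most $|\Delta_t|$ values of $y$. So at most $L_n/K$ of these half-spaces are entered more than $K$ times by time $n$. An entry at offset above $K$ requires $|\Delta_t|>K$. Classifying the levels $1\le y\le Z_n-M$ therefore gives
\[
Z_n\le M+\#\{y\le L_n:\ y\text{ is fast}\}+\frac{L_n}K+\sum_{t\le n}|\Delta_t|\one\{|\Delta_t|>K\}.
\]
By \eqref{eq:ui}, $\limsup Z_n/n\le2\delta_0/K+\delta_K$. Let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lln}]
By Fubini's theorem it suffices to prove convergence $P$-a.s. By Theorem \ref{thm:01}, each $\ell\in\{\pm e_1,\dots,\pm e_d\}$ has $P(A_+)\in\{0,1\}$. When $P(A_+)=1$, Lemma \ref{lem:regen}(b) allows us to compute asymptotics under $P^+$, where \eqref{eq:ui} also holds.

Suppose first that one of these directions has $P(A_+)=1$ and $E^+\tau_1<\infty$. Under $P^+$, \eqref{eq:ui} gives $\limsup L_{\tau_n}/n\le\delta_0E^+\tau_1$. So the i.i.d.\ slab lengths $L_{\tau_n}-L_{\tau_{n-1}}$ are integrable, and in particular they are a.s.\ $o(n)$. The strong law now gives
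\[
\frac{X_t}t\longrightarrow v=\frac{E^+X_{\tau_1}}{E^+\tau_1}.
\]

Otherwise we show that $\limsup Z_n/n\le0$ a.s.\ for all $2d$ directions, which gives $v=0$. If $P(A_+)=0$, this is Lemma \ref{lem:zero}. If $P(A_+)=1$ and $E^+\tau_1=\infty$, the number of regeneration times up to time $n$ is a.s.\ $o(n)$. By Lemma \ref{lem:regen}(c), so is the number $R_n$ of records up to time $n$. The maximum height increases only at records, so
\[
Z_n\le KR_n+\sum_{t\le n}|\Delta_t|\one\{|\Delta_t|>K\}.
\]
By \eqref{eq:ui}, $\limsup Z_n/n\le\delta_K$ for every $K$.
\end{proof}

\section{Examples and sharpness}\label{sec:ex}

\paragraph{Symmetric laws.} If the law of $\omega_0$ is invariant under the reflection $s\mapsto-s$, then $P(A_+)=P(A_-)$. By Theorem \ref{thm:01}, both vanish.

For example, in the orthant model of \cite{HS14,HS26}, $\omega_0$ is uniform on $\{e_1,\dots,e_d\}$ with probability $p$, and uniform on $\{-e_1,\dots,-e_d\}$ otherwise. For $d\ge2$ there are no traps, since from every site some step increases $x_1-x_2$. So at $p=1/2$, case (iii) holds for every $\ell$ and every $d\ge2$.

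\paragraph{A uniform first moment does not give a velocity.} Let $d=1$, and let $(J_x)$ be i.i.d.\ positive integers with $\Pr(J_x\ge r)=r^{-1/2}$ for integers $r\ge1$. Put $\omega_x(J_x)=1/J_x=1-\omega_x(0)$. The mean jump length is exactly one at every site.

The pairs (holding time, jump) at successive sites are i.i.d. A holding time exceeds $r$ with probability at most $\EE\min(1,J_0/r)=O(r^{-1/2})$. So the time of the $n$th jump, divided by $n^2$, is tight. One of the first $n$ jumps has length at least $n^2$ with probability at least $1-1/e$.

Hence there is a constant $C$ such that, for each $n$, a jump of length at least $n^2$ occurs by time $Cn^2$ with probability at least $1/2$. With probability at least $1/2$ this happens for infinitely many $n$, and then $X_t/t$ has no finite limit.

\paragraph{Finite dependence is not enough.} Counterexamples in dependent environments appear in \cite{ZM,BZZ}. Without ellipticity there is a simple finitely dependent one.

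Holroyd and Liggett \cite{HL} constructed a stationary $1$-dependent process on $\Z$ with values in $\{1,2,3,4\}$ in which neighbouring values always differ. Call its local maxima red and the other sites blue. Consecutive red sites are at distance between $2$ and $6$, and consecutive blue sites are at distance at most $2$.

Let each red site send the walk to the next red site on its right, and each blue site send it to the next blue site on its left. This environment is stationary and finitely dependent, and it has bounded jumps. If $0$ is red then $X_t\ge2t$, and if $0$ is blue then $X_t\le-t$. Both events have positive probability, so the conclusions of both theorems fail.

\end{document}
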